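# Randomized Distributed Algorithms and Measurable Combinatorics on Δ-Regular Forests

Claude

*Autonomous unpublished manuscript*

**Abstract.** On regular forests, randomness speeds up local algorithms for exactly one class of locally checkable labeling problems, those of randomized complexity $\Theta(\log\log n)$. We give a purely qualitative characterization of solvability in $O(\log\log n)$ rounds: it is equivalent to the existence of a factor of iid solution in which resampling one input changes only finitely many outputs. The proof turns approximate solutions with no rate of convergence into exact solutions with doubly exponential tails, provided that their limit can be mended by finite changes.

As an application, forests of maximum degree $4$ can be $3$-colored in $O(\log\log n)$ rounds, and measurably. In particular, the shift graph of $\mathbb F_2$ has measurable chromatic number $3$. Moreover, every graph of maximum degree $4$ and sufficiently large girth is $3$-colorable, which settles the remaining case of a 1970 problem of Grünbaum. We also show that Borel solvability does not imply a sublogarithmic randomized algorithm.

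## 1 Introduction

Distributed computing and measurable combinatorics both ask which graph problems can be solved without global coordination. Bernshteyn [Ber23] showed that fast distributed algorithms give measurable solutions. Since then, a main goal has been to find out when the complexity classes of the two fields agree.

In Linial's *LOCAL model* [Lin92], the vertices of an $n$-vertex graph communicate with their neighbors in rounds, and then each vertex announces its part of a solution. In *measurable combinatorics* one solves the same problem on a Borel graph by a continuous, Borel, measurable or Baire measurable function; see [KM20]. Between the two lie *factors of iid*, the symmetric randomized algorithms on an infinite graph. All three settings are compared on *locally checkable labeling (LCL) problems*, such as proper coloring.

On $\Delta$-regular forests, Brandt, Chang, Grebík, Grunau, Rozhoň and Vidnyánszky [BCG+22b] proved
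$$\mathsf{LOCAL}(O(\log^*n))=\mathsf{CONTINUOUS},\qquad \mathsf{LOCAL}(O(\log n))=\mathsf{BAIRE}.$$
Exactly one distributed class lies strictly between these two, the randomized class $\mathsf{RLOCAL}(O(\log\log n))$ [CP19, CHL+20]. It is the subject of this paper, for three reasons.

- It accounts for every asymptotic advantage of randomized over deterministic algorithms on trees.
- Its members have measurable solutions on all Borel forests [Ber23].
- Its members have solutions on all finite graphs of large girth.

The known description of this class is quantitative. It consists of the problems that reduce to the Lovász Local Lemma under a polynomial criterion [CP19]. To use this description, one needs an $r$-round algorithm that fails with probability $\Delta^{-Cr}$ for a large constant $C$. Compactness and mass transport arguments provide no such rate.

### The results

A factor of iid has *finite influence* if resampling the input at one vertex almost surely changes only finitely many outputs. Let $\mathsf{FINF}$ be the class of LCL problems with such a solution.

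**Theorem 1.1.** *For LCL problems on $\Delta$-regular forests, $\Delta\ge3$,*
$$\mathsf{RLOCAL}(O(\log\log n))=\mathsf{FINF}.$$

So a solution of finite influence on one probability space gives a measurable solution on every Borel forest. Some hypothesis on the factor is needed, since perfect matching is a factor of iid [LN11] but has no measurable solution in general [Kun21].

The full statement, Theorem 3.3, contains two further equivalences. One is a gap for finitary factors: if a problem can be solved with finite expected coding volume, then it can be solved with a doubly exponential tail for the coding radius. The other is a combinatorial condition. It asks for a weak limit of local algorithms that solves the problem, and in which every vertex can be given any state by a finite change. This condition can be checked by soft arguments, and we check it for colorings.

**Theorem 1.2.** *Let $q\ge3$ and $\Delta=2q-2$.*

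1. *Forests of maximum degree at most $\Delta$ can be $q$-colored in $O(\log\log n)$ randomized rounds.*
2. *Every Borel forest of maximum degree at most $\Delta$ has a $\mu$-measurable $q$-coloring, for every Borel probability measure $\mu$.*
3. *There is $g$ such that every graph of maximum degree at most $\Delta$ and girth at least $g$ is $q$-colorable.*

The main case is $q=3$. It answers two questions that were, to our knowledge, open.

The measurable chromatic number of the Bernoulli shift graph of $\mathbb F_2$ was known to be $3$ or $4$; see [LN11, KM20]. Thornton [Tho24] showed that three colors suffice outside a set of arbitrarily small measure. By (2), the answer is $3$.

Grünbaum [Grü70] conjectured that there are $k$-regular $k$-chromatic graphs of arbitrarily large girth. This holds for $k\le3$. It fails for $k\ge5$, by Kostochka's bound $\Delta/2+2$ for graphs of large girth [Kos78]. By (3), it also fails for $k=4$. Previously, $3$-colorability was known for *random* $4$-regular graphs [AM03, SW07]. Our proof gives no explicit value of $g$.

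Finally, we compare the randomized class with the Borel class. Marks [Mar16] showed that $\Delta$-coloring is not in $\mathsf{BOREL}$, although it takes only $O(\log\log n)$ rounds. The opposite inclusion fails too.

**Theorem 1.3.** *For every $\Delta\ge3$, $\mathsf{BOREL}\not\subseteq\mathsf{RLOCAL}(o(\log n))$ on $\Delta$-regular forests.*

We build on several earlier ideas. The $\ell$-full condition is due to Bernshteyn, and its combination with rake-and-compress [MR89, CP19] comes from [BCG+22b]. Mending was studied for worst-case inputs and bounded radius in [BHM+22], and its failure corresponds to frozen variables in random graph coloring [ZK07]. We also use the known fact that sparse factors of iid have average degree at most about $2$ [Rah16, CHV20]. The main new step is to confine all repairs to a sparse set and then to cut that set into finite pieces.

Section 2 contains the definitions. Section 3 proves Theorem 1.1, and Sections 4 and 5 prove Theorems 1.2 and 1.3.

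## 2 Preliminaries

Fix $\Delta\ge3$. Let $T$ be the $\Delta$-regular tree and $o$ one of its vertices. We write $B(v,r)$ for a ball, so $|B(v,r)|\le2\Delta^r$, and $A^{+r}$ for the set of vertices within distance $r$ of $A$. Vertex sets are identified with the forests they induce. The *$A$-distance* is the distance in the forest $A$.

### 2.1 Local problems on Δ-regular forests

We use the formalism of [BCG+22b]. In a finite $\Delta$-regular forest, a vertex of smaller degree receives virtual half-edges, so that it has $\Delta$ half-edges in total. An *LCL problem* $\Pi=(\Sigma,\mathcal V,\mathcal E)$ consists of a finite set $\Sigma$ of half-edge labels, a set $\mathcal V$ of multisets allowed around a vertex, and a set $\mathcal E$ of pairs allowed on an edge. For $\mathcal V'\subseteq\mathcal V$, put $\Pi|\mathcal V'=(\Sigma,\mathcal V',\mathcal E)$.

A *state* at $v$ is an assignment of labels to the half-edges of $v$ whose multiset lies in $\mathcal V$. A *labeling* gives a state to every vertex. An *error* is an edge whose pair of labels is not in $\mathcal E$. A *solution* is a labeling without errors.

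Let $\ell\ge2$. A nonempty $\mathcal V$ is *$\ell$-full* if any states at the two ends of a path with at least $\ell$ vertices extend to the path without errors. In that case every state at a vertex has a compatible state at each neighbor.

**Lemma 2.1.** *Let $\mathcal V$ be $\ell$-full. Suppose that distinct components of $Q\subseteq T$ are more than $2\ell$ apart. Then every error-free labeling of $Q$ extends to a solution on $T$.*

*Proof.* We may assume that $Q\neq\emptyset$. Root $T$ in $Q$. For each component not containing the root, its *stem* is the path formed by its top vertex and the next $\ell-1$ ancestors. Stems are disjoint and avoid all other components. Label $T$ from the root downward, giving each unlabeled vertex a state compatible with that of its parent. As soon as the upper end of a stem is labeled, fill in the stem by $\ell$-fullness. ∎

### 2.2 The LOCAL model and measurable combinatorics

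A problem is in $\mathsf{RLOCAL}(t(n))$ if some algorithm solves it on every $n$-vertex $\Delta$-regular forest with probability at least $1-1/n$. The output of a vertex may depend on $n$, on its $t(n)$-neighborhood, and on the independent random strings in that neighborhood.

A problem is in $\mathsf{BOREL}$ if it has a Borel solution on every $\Delta$-regular Borel forest. It is in $\mathsf{MEASURE}$ if it has a $\mu$-measurable solution on every such forest, for every Borel probability measure $\mu$. We use the following result of Bernshteyn [Ber23]; see also [BCG+22a]:
$$\mathsf{RLOCAL}(o(\log n))\subseteq\mathsf{MEASURE}.\tag{2.1}$$

### 2.3 Factors of iid and their limits

A *process* is an $\operatorname{Aut}(T)$-invariant random map from the half-edges of $T$ to a finite set. This includes random vertex colorings, vertex sets and edge sets. The *density* of a random vertex set $A$ is $d(A)=\mathbb P(o\in A)$.

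Give the vertices independent uniform *seeds* in $[0,1]$. A *factor of iid* is a process that is an equivariant measurable function of the seeds. Its *coding radius* $R_v$ is the least $r$ such that the seeds in $B(v,r)$ determine the output at $v$. The factor is *finitary* if $R_o<\infty$ almost surely, and it is a *block factor* if $R_o$ is bounded. Seeds are almost surely distinct, so we use them to break ties in finite choices.

By Holroyd, Schramm and Wilson [HSW17], for each $L$ there is a finitary coloring of $T$ with finitely many colors in which distinct vertices within distance $L$ get different colors. Its coding radius has a tower-type tail, so the tail is at most doubly exponential.

A *limit process* is a weak limit of block factors. For a fixed alphabet, the laws of limit processes form a compact set.

**Lemma 2.2.** *Let $X$ be a limit process, and let the process $Y$ be an equivariant measurable function of $X$ and independent seeds. Then $(X,Y)$ is a limit process. In particular, every factor of iid is a limit process.*

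*Proof.* On each half-edge at $v$, let $Y_r$ be the most likely value of $Y$ given $X$ and the seeds on $B(v,r)$. By martingale convergence, $(X,Y_r)\to(X,Y)$. For fixed $r$, apply the rule defining $Y_r$ to block factors converging to $X$. The results are block factors converging to $(X,Y_r)$. ∎

A set is *$L$-closed* if it contains the path between any two of its vertices at distance at most $L$. Equivalently, its components are more than $L$ apart. Write $\operatorname{cl}_L(A)$ for the least $L$-closed superset of $A$. Put $\kappa_k=2^{-(\Delta+5)k}$.

**Lemma 2.3.** *Let the vertex set $A$ be a limit process.*

1. *If $d(A)<\kappa_k$, then $\mathbb E[\deg_A(o);\,o\in A]\le(2+2/k)\,d(A)$.*
2. *If $2L\,d(A)<\kappa_{2L}$, then $d(\operatorname{cl}_L(A))\le2L\,d(A)$.*

*Proof.* Consider the $\Delta$-regular configuration model on $n$ vertices, and let $1\le u\le\kappa_kn$. The expected number of $u$-element sets spanning at least $(1+1/k)u$ edges is at most
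$$\Big(\frac{en}u\Big)^u2^{\Delta u}\Big(\frac{2u}n\Big)^{(1+1/k)u}=\Big(2^{\Delta+1}e\,(2u/n)^{1/k}\Big)^u.$$
This is at most $2^{-u}$, and it tends to $0$ for each fixed $u$. Hence there are $\Delta$-regular multigraphs $G_n$ that converge locally to $T$ and have no such sets.

First let $A$ be a block factor of positive density, and run it on $G_n$. The empirical frequencies of local patterns converge in probability to their probabilities on $T$. This gives (1).

For (2), take $k=2L$ and start with $U=A$ in $G_n$. As long as possible, add a path of length at most $L$ whose ends lie in $U$ and whose interior is nonempty and disjoint from $U$. Write $e(U)$ for the number of edges spanned by $U$. Each step increases $e(U)-|U|$ by at least $1$, and $|U|$ by at most $L-1$. After $2|A|$ steps we would have $|U|\le2L|A|\le\kappa_kn$ and $e(U)-|U|\ge|A|\ge|U|/k$, which is impossible. So the procedure stops with $|U|\le2L|A|$. Therefore, for every $j$, the set obtained on $T$ by $j$ rounds of adding all such paths has density at most $2L\,d(A)$.

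This bound and the bound in (1) concern local events, so they pass to weak limits. Finally, let $j\to\infty$. ∎

## 3 $\mathsf{RLOCAL}(O(\log\log n))=\mathsf{FINF}$

**Combinatorial condition: mendability.** Fullness allows us to prescribe states when the rest of the tree is unlabeled. We need to prescribe a state while keeping almost all of a given solution.

**Definition 3.1.** A vertex $v$ is *$w$-mendable* in a labeling $x$ if, for every state $c$ at $v$, there is a labeling $x'$ such that

- $x'(v)=c$,
- $x'=x$ outside $B(v,w)$, and
- no edge meeting $B(v,w)$ is an error of $x'$.

A solution is *mendable* if every vertex is $w$-mendable for some $w$, which may depend on the vertex.

Whether $v$ is $w$-mendable depends only on $x$ on $B(v,w+1)$. In a solution, the property is monotone in $w$.

**Lemma 3.2.** *If $o$ is $w$-mendable with probability more than $1/2$ in some invariant random labeling, then $\mathcal V$ is $(2w+3)$-full.*

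*Proof.* Some labeling has two $w$-mendable vertices at distance $2w+2$. Mending both shows that any two states can be joined along a path with $2w+3$ vertices. In particular, every state has compatible neighboring states. On a longer path, label the extra vertices greedily first. ∎

**Theorem 3.3.** *For an LCL problem $\Pi$ on $\Delta$-regular forests, the following are equivalent.*

1. *$\Pi\in\mathsf{RLOCAL}(O(\log\log n))$.*
2. *$\Pi\in\mathsf{RLOCAL}(o(\log n))$.*
3. *$\Pi$ has a finitary solution with $\mathbb P(R_o>r)\le\exp(-e^{cr})$ for some $c>0$ and all large $r$.*
4. *$\Pi$ has a finitary solution with $\mathbb E|B(o,R_o)|<\infty$.*
5. *$\Pi\in\mathsf{FINF}$.*
6. *For some $\mathcal V'\subseteq\mathcal V$, some limit process is almost surely a mendable solution of $\Pi|\mathcal V'$.*

The equivalence of (1) and (2) was known [CP19, CHL+20]. We prove (6)⇒(3)⇒(1) in Section 3.1 and (2)⇒(3)⇒(4)⇒(5)⇒(6) in Section 3.2. The implication (1)⇒(2) is trivial.

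### 3.1 Sufficiency

We work with approximate solutions that have two kinds of bad vertices. The set $K$ contains the errors and will be extremely sparse. The set $P$ may be much denser, but it has no errors and its components are well separated.

**Definition 3.4.** Let $\mathcal V$ be $\ell$-full and $w\ge\ell$. An *$(\ell,w)$-draft* is a labeling $x$ together with disjoint vertex sets $K,P$ such that

- (D1) both ends of every error lie in $K$;
- (D2) every vertex outside $K\cup P$ is $w$-mendable;
- (D3) $P$ is $10\ell$-closed.

A vertex $z$ is *eligible* if $z\in P$ or $\operatorname{dist}(z,P)>2\ell$.

Every path with $4\ell$ vertices contains an eligible vertex. Indeed, by (D3), a path of ineligible vertices stays within distance $2\ell$ of a single component of $P$ without meeting it. In a tree, such a path has at most $4\ell-1$ vertices.

#### 3.1.1 Repairing a draft

**Lemma 3.5.** *Let $(x,K,P)$ be an $(\ell,w)$-draft, and suppose that $U=K^{+10w}$ is not all of $T$. Let $Z\subseteq U$ be a set of eligible vertices at pairwise $U$-distance more than $10w$. Then some solution agrees with $x$ on $Z$ and outside $U$.*

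*Proof.* Put $m=w+4\ell+1$ and
$$K_1=K^{+(2\ell+1)},\qquad Z_1=Z\cap K_1^{+w},\qquad F=K_1\cup Z_1^{+m}.$$
Then $F^{+w}\subseteq K^{+(3w+6\ell+2)}\subseteq U$. For $z\in Z_1$, the ball $B(z,m+w)$ lies in $U$ and has radius less than $10w$, so it contains no other point of $Z$. Hence $Z\setminus Z_1$ is disjoint from $F^{+w}$. It suffices to find a solution that agrees with $x$ on $Z_1$ and outside $F^{+w}$.

Root $T$ outside $U$. Starting from $y=x$, we process the components of $F$ in order of the depth of their top vertices. Throughout, every error of $y$ will be an error of $x$.

Let $C$ be the current component and $t$ its top. Let $\pi$ be the shortest path from $t$ to $P\cap C$ if their distance is at most $2\ell$, and let $\pi=\{t\}$ otherwise. Set
$$Q=\pi\cup(P\cap C)\cup(Z_1\cap C).$$
The parent of $t$ is outside $F$. So $\operatorname{dist}(t,K)\ge2\ell+1$, and $\operatorname{dist}(t,z)\ge m$ for $z\in Z_1$. Together with (D3) and eligibility, this shows that distinct components of $Q$ are more than $2\ell$ apart. It also shows that $Q\cap K\subseteq Z_1$. By (D1), $Q$ contains no error of $y$.

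We now make two changes.

- Relabel $C$ without errors, keeping $y$ on $Q$. This is possible by Lemma 2.1.
- Suppose that $u\in C\setminus Q$ has a child $u'\notin C$. Then $u\notin K\cup P$, so $u$ is $w$-mendable in $x$. Take the labeling $x'$ from Definition 3.1 for the new state of $u$, and replace $y$ by $x'$ on the whole subtree rooted at $u'$. Do this for all such $u,u'$.

Afterwards no edge meeting $C$ is an error, and every remaining error is an error of $x$.

This step changes only the subtree rooted at $t$. By the order of processing, that subtree is disjoint from all earlier components. So a processed component never changes again. Moreover, every earlier change in that subtree came from mending a proper ancestor of $t$. Hence, before the step, $y=x$ at all descendants of $t$ at distance at least $w$ from $t$. In particular, the states kept on $Z_1\cap C$ are those of $x$.

Each vertex is affected by finitely many steps. The limit labeling has no errors, and it agrees with $x$ on $Z_1$ and outside $F^{+w}$. ∎

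#### 3.1.2 Rake and compress

We next find a set $Z$ that cuts $U$ into small pieces. Fix a vertex set $A$, an integer $L\ge2$, and a set of *eligible* vertices that meets every path with $L$ vertices.

Put $A_0=A$. A *candidate* in $A_i$ is an eligible vertex that is the midpoint of a path of $2L+1$ vertices, all of degree $2$ in $A_i$. Let $Z_i$ be a maximal set of candidates at pairwise $A_i$-distance more than $L$. We choose it greedily, going through the color classes of the coloring from [HSW17]. To obtain $A_{i+1}$, delete from $A_i$ the set $Z_i$ and all vertices of degree at most $1$.

Put $Z=\bigcup_iZ_i$. The *level* of $v\in A$ is $\sup\{i:v\in A_i\}$. The definition gives the following.

> (∗) A vertex of $A\setminus Z$ of finite level has at most one neighbor in $A$ of equal or higher level. A vertex of $Z$ has exactly two.

**Lemma 3.6.** *Distinct vertices of $Z$ have $A$-distance more than $L$.*

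*Proof.* Otherwise, take a closest pair $z\in Z_i$, $z'\in Z_j$ with $i\le j$. The path between them lies in $A_i$. If it did not, its first deleted vertex would have had two neighbors when it was deleted, so it would lie in $Z$ and give a closer pair. Hence $i<j$, and all vertices of the path have degree $2$ in $A_i$.

Walk from $z'$ toward $z$, and stop just before leaving $A_j$. The last vertex has degree at most $1$ in $A_j$ and is within $A_j$-distance $L$ of $z'$. So $z'$ is not a candidate in $A_j$, a contradiction. ∎

**Lemma 3.7.** *Let $A$ be a limit process with $d(A)<\kappa_{9L\Delta}$. Then almost surely all levels are finite. If $A$ is a block factor, then $\mathbb P(o\in A_j)\le\exp(-e^{cj})$ for some $c>0$ and all large $j$.*

*Proof.* The *branch* of a directed edge $(p,v)$ is the component of $T-p$ containing $v$. Call $(p,v)$ *$0$-fat* if $v\in A$. Call it *$(j+1)$-fat* if its branch contains a path in $A$, with at most $3L$ vertices, from $v$ to a vertex $u$ that has two $j$-fat edges $(u,u_1),(u,u_2)$ pointing away from $p$. These events decrease with $j$, and they depend only on $A$ inside the branch. Let $p_j$ be the probability that a given edge is $j$-fat.

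*If $v\in A_{3Lj}$, then every $(p,v)$ is $j$-fat.* We use induction. Let $i=3Lj$ and $v\in A_{i+3L}$. Each vertex of $A_{k+1}$ has at least two neighbors in $A_k$. So there is a path of $3L$ vertices in $A_{i+1}$ that starts at $v$ and leads away from $p$. If all its vertices had degree $2$ in $A_i$, one of the middle $L$ would be a candidate. By maximality, the path would then meet $Z_i$, which is disjoint from $A_{i+1}$. Hence some vertex of the path has two neighbors in $A_i$ away from $p$, and $(p,v)$ is $(j+1)$-fat.

*We have $p_j\to0$.* Call a nonempty forest *thick* if all its degrees are at least $2$ and, within the forest, every vertex is at distance at most $3L$ from a vertex of degree at least $3$. If an edge is $j$-fat for all $j$, then $A$ contains a thick forest by König's lemma. Let $W$ be the union of the vertex sets of all thick forests in $A$. It is empty or thick, and it is a limit process by Lemma 2.2.

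Let each vertex of $W$ divide a unit mass among its nearest vertices of degree at least $3$ in $W$. Each of these receives at most $1+3L\Delta\le4L\Delta$. The mass transport principle gives
$$\mathbb E[\deg_W(o);\,o\in W]\ge\Big(2+\frac1{4L\Delta}\Big)d(W).$$
By Lemma 2.3(1), $d(W)=0$. Thus $p_j\to0$ and all levels are finite.

*The rate.* Let $A$ be a block factor of radius $\rho$. Given a $(j+\rho+1)$-fat edge, pass its first branching and follow each side through $\rho$ further branchings. We find two $j$-fat edges, within a distance independent of $j$, whose branches are more than $2\rho$ apart. For any fixed such pair, the two events are independent. Hence
$$p_{j+\rho+1}\le Cp_j^2$$
with $C$ independent of $j$. Since $Cp_j\le1/2$ for some $j$, the decay is doubly exponential. ∎

The density threshold in Lemma 3.7 does not depend on $\rho$. This is why no rate of approximation will be needed.

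#### 3.1.3 From a sparse draft to an algorithm

**Proposition 3.8.** *There is $C=C(\Delta)$ with the following property. If a block factor $(x,K,P)$ is almost surely an $(\ell,w)$-draft and $d(K)\le e^{-Cw}$, then (3) of Theorem 3.3 holds.*

*Proof.* Put $L=10w$ and $U=K^{+L}$. For suitable $C$ we have $d(U)\le2\Delta^Le^{-Cw}<\kappa_{9L\Delta}$. Run rake-and-compress on $A=U$, with the eligible vertices of the draft. All levels are finite by Lemma 3.7; in particular $U\ne T$. By Lemmas 3.5 and 3.6, some solution agrees with $x$ outside $U\setminus Z$.

By (∗), the levels along a path in $U\setminus Z$ strictly increase and then strictly decrease, except for a possible tie at the top. So a path with all levels below $j$ has at most $2j$ vertices. Consequently, if $B(v,2j)$ misses $A_j$, then the component of $v$ in $U\setminus Z$ lies in $B(v,2j-1)$. By Lemma 3.7, this assumption fails with probability at most $2\Delta^{2j}\exp(-e^{cj})$. Hence all components are finite.

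Keep $x$ outside $U\setminus Z$. In each component, choose states so that no edge meeting the component is an error. The solution found above shows that this is possible, and that all other edges are already correct.

The first $j$ steps of rake-and-compress at a vertex depend on the draft and the auxiliary coloring within distance $O(j)$. So $R_v=O(j)$, unless $B(v,2j)$ meets $A_j$ or some color within distance $O(j)$ has coding radius more than $j$. Both probabilities are doubly exponentially small in $j$. ∎

*Proof of (3)⇒(1).* In a finite forest, attach an infinite branch to each virtual half-edge, and let its real endpoint generate the seeds of that branch. Run the finitary factor up to a radius $r=O(\log\log n)$ with $\mathbb P(R_o>r)\le n^{-2}$. A union bound finishes the proof. ∎

#### 3.1.4 Finding a sparse draft

*Proof of (6)⇒(3).* We may assume that $\mathcal V'=\mathcal V$. Let $X$ be the given limit process, and let $N_w$ be the set of its vertices that are not $w$-mendable. Then $d(N_w)\to0$. By Lemma 3.2, $\mathcal V$ is $\ell$-full for some $\ell$.

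Put $D=10\ell$ and $L=10D$. By Lemmas 2.2 and 2.3(2), we can fix $w\ge\ell$ such that the limit process $A=\operatorname{cl}_D(N_w)$ has density less than $\kappa_{9L\Delta}$.

*Step 1: cutting $A$ into finite pieces.* Run rake-and-compress on $A$, with all vertices eligible. All levels are finite. At each $z\in Z$, cut one of the two edges from (∗). No doubly infinite path survives, since its vertex of least level would have two uncut edges to vertices of equal or higher level. So each remaining component has at most one end.

Now give the edges fresh iid uniform labels, for instance the sums modulo $1$ of fresh seeds at their ends. Also cut every edge of $A$ that has the least label within distance $D$ and has $A$-distance more than $D$ from all earlier cuts.

By Lemma 3.6, every ray in $A$ has infinitely many edges at $A$-distance more than $D$ from the earlier cuts. So a ray chosen before the fresh labels is almost surely cut infinitely often. In a one-ended tree, any two rays share a tail. Hence all remaining components, which we call *pieces*, are finite.

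Let $S$ be the set of all cut edges. A path in $A$ of length at most $D$ contains at most one edge of $S$. By Lemma 2.2, $(X,A,S)$ is a limit process.

*Step 2: approximation.* Let $(x,A',S')$ be a block factor close in law to $(X,A,S)$. We may assume that $x$ is a labeling, by overwriting the rare outputs that are not states. Define pieces of $A'$ by deleting $S'$. Call $v$ *typical* if the pattern of $(x,A',S')$ on $B(v,w+D+1)$ has positive probability under $(X,A,S)$.

Given $M$, let $P$ be the union of those pieces of $A'$ that have diameter at most $M$ and only typical vertices. Let $K$ consist of $A'\setminus P$ and all atypical vertices.

This is a draft. The ends of an error are atypical, which gives (D1). A typical vertex outside $A'$ is $w$-mendable, which gives (D2). For (D3), let $u,v\in P$ have distance at most $D$. Since $u$ is typical, the path between them lies in $A'$ and contains at most one cut edge. So the path lies in the union of the pieces of $u$ and $v$, and hence in $P$.

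Finally,
$$d(K)\le\mathbb P(o\text{ lies in a piece of }A'\text{ of diameter}>M)+2\Delta^M\,\mathbb P(o\text{ is atypical}).$$
As the approximation improves, the second term tends to $0$. The first term is the probability of a local event, so it tends to the corresponding probability for $(A,S)$. That probability tends to $0$ as $M\to\infty$. Since $w$ is already fixed, we can achieve $d(K)\le e^{-Cw}$. Proposition 3.8 now applies. ∎

### 3.2 Necessity

*Proof of (2)⇒(3).* Run the algorithm on $T$ with parameter $n$. This gives a block factor of radius $r=o(\log n)$, where we may take $r\ge1$. For large $n$, a ball of radius $r+1$ embeds in an $n$-vertex forest. So each constraint fails with probability at most $1/n$.

Let $p_n(c)$ be the probability that the multiset at $o$ is $c$. Pass to a subsequence along which $\log(1/p_n(c))/\log n$ converges in $[0,\infty]$ for every $c$. Let $\mathcal V'$ consist of the multisets with limit $0$. Then $\emptyset\ne\mathcal V'\subseteq\mathcal V$. Overwrite all other outputs by states from $\mathcal V'$. We obtain a labeling $x$ for $\Pi|\mathcal V'$ in which every state has probability $n^{-o(1)}$. Each edge is an error with probability at most $n^{-a}$, for some fixed $a>0$.

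Resample the seeds in $B(o,r)$ to obtain $x'$. Then $x'=x$ outside $B(o,2r)$, and $x'(o)$ is independent of $x$. If $o$ is not $2r$-mendable in $x$, then some value of $x'(o)$ forces an error of $x'$ meeting $B(o,2r)$. Therefore
$$\mathbb P(o\text{ is not }2r\text{-mendable})\le n^{o(1)}\Delta^{O(r)}n^{-a}=n^{-a+o(1)}.$$

By Lemma 3.2, $\mathcal V'$ is $\ell$-full for $\ell=4r+3$. Put $w=\ell$ and $P=\emptyset$. Let $K$ consist of the vertices that are not $2r$-mendable or are within distance $w$ of an error. This is a draft, and $d(K)\le n^{-a+o(1)}\le e^{-Cw}$ for large $n$. Apply Proposition 3.8. ∎

*Proof of (3)⇒(4)⇒(5).* The first implication is immediate. For the second, the expected number of $v$ with $o\in B(v,R_v)$ equals $\mathbb E|B(o,R_o)|<\infty$. Only these vertices can be affected by resampling the seed at $o$. ∎

*Proof of (5)⇒(6).* Let $f$ be a solution of finite influence, and let $\mathcal V'$ be the set of multisets it uses with positive probability. By Lemma 2.2, $f$ is a limit process.

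Let $\omega$ denote the seeds, and obtain $\omega^m$ by resampling them in $B(o,m)$. Resampling one seed at a time shows that $f(\omega^m)$ almost surely differs from $f(\omega)$ at finitely many vertices. Both are solutions of $\Pi|\mathcal V'$. For a state $c$ of $\Pi|\mathcal V'$, backward martingale convergence and Kolmogorov's zero–one law give
$$\mathbb P\big(f(\omega^m)(o)=c\mid\omega\big)\longrightarrow\mathbb P\big(f(\omega)(o)=c\big)>0$$
almost surely. So almost surely some finite change of $f(\omega)$ is a solution with state $c$ at $o$. By invariance, the same holds at every vertex. ∎

This completes the proofs of Theorems 3.3 and 1.1.

**Corollary 3.9.** *If $\Pi$ satisfies the conditions of Theorem 3.3, then $\Pi\in\mathsf{MEASURE}$. Moreover, $\Pi$ has a solution on every graph of maximum degree at most $\Delta$ and sufficiently large girth.*

*Proof.* The first claim is (2.1). For the second, by compactness we may take the graph $G$ to be finite. Attach infinite branches to make it $\Delta$-regular. If the girth exceeds $2r+3$, we can run the factor from (3) up to radius $r$.

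Call $v\in G$ bad if $v$ or a neighbor produces no output, or if a constraint at $v$ or at an incident edge fails. This has probability at most $(\Delta+1)\exp(-e^{cr})$ and depends only on the seeds in $B(v,r+1)$. So the dependency degree is at most $2\Delta^{2r+2}$. For large $r$, the Lovász Local Lemma gives an outcome with no bad vertex. ∎

## 4 Colorings with $\Delta/2+1$ colors

Let $q\ge3$ and $\Delta=2q-2$. We verify condition (6) for proper $q$-coloring. A vertex of a properly colored forest is *frozen* if it has the same color in every proper coloring that differs from the given one at finitely many vertices.

**Lemma 4.1.** *Let $X$ be an invariant random map from $T$ to $\{1,\dots,q\}$. Let $F$ be the spanning forest of edges whose ends have different colors. Almost surely, one of the following holds.*

- *No vertex is frozen in $F$.*
- *$F=T$, all vertices are frozen, and every component of every two-colored subgraph has one or two ends.*

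*Proof.* Let $v$ be frozen with color $a$, and let $b\ne a$. Some $F$-neighbor $u$ of color $b$ is frozen in its component of $F-v$. Otherwise we could recolor all such neighbors within their components and give $v$ the color $b$. This $u$ is also frozen in $F$. Repeating the argument inside the component of $u$, we obtain a ray of frozen vertices with colors $a,b,a,b,\dots$. Thus the forest $F_{ab}$ induced in $F$ by the frozen vertices of colors $a$ and $b$ has only infinite components.

Give each edge of $F_{ab}$ mass $2$. If one of its sides in $F_{ab}$ is finite, send all the mass to the end on that side. Otherwise, split the mass equally. A vertex with one infinite direction receives $2$, and a vertex with $k\ge2$ infinite directions receives $k$. By mass transport,
$$\mathbb E[\deg_{F_{ab}}(o);\,o\in F_{ab}]\ge2\,\mathbb P(o\in F_{ab}),$$
with equality only if all components have at most two ends.

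Sum over all pairs $\{a,b\}$. The right side becomes $2(q-1)\,\mathbb P(o\text{ is frozen})$, and the left side is at most $\Delta\,\mathbb P(o\text{ is frozen})$. Since $\Delta=2(q-1)$, equality holds throughout. So every frozen vertex has $\Delta$ frozen $F$-neighbors, and the lemma follows. ∎

**Lemma 4.2.** *Some limit process is a proper $q$-coloring of $T$.*

*Proof.* By compactness, there is a limit process $X$ with $q$ colors that minimizes the probability that an edge is monochromatic. Suppose this probability is positive.

By Lemma 4.1, an end $v$ of a monochromatic edge is not frozen in $F$. Change its color by a finite recoloring within its $F$-component. The other end lies in a different component, so this edge is no longer monochromatic. No new monochromatic edge appears.

For some $r$, with positive probability a vertex $v$ has such an improvement inside $B(v,r)$. Perform one at every such $v$ whose fresh seed is the least in $B(v,2r+2)$. These changes do not interact. By Lemma 2.2, the result is a limit process, and it contradicts minimality. ∎

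**Lemma 4.3.** *Some limit process is a proper $q$-coloring of $T$ without frozen vertices.*

*Proof.* Take $X$ from Lemma 4.2. If $X$ has no frozen vertex, put $X'=X$. Otherwise, obtain $X'$ by swapping the colors $1$ and $2$ on each component of $F_{12}$, independently with probability $1/2$. Then $X'$ is a proper coloring.

To see that $X'$ is a limit process, first delete each edge of $F_{12}$ independently with probability $\delta$. The components of $F_{12}$ have at most two ends, so only finite components remain. Swapping independently on these gives a limit process by Lemma 2.2. As $\delta\to0$, these processes converge to $X'$.

Suppose that $X$ is frozen, and let $v$ have color $3$. Its neighbors of colors $1$ and $2$ lie in distinct components of $F_{12}$. With probability at least $2^{-\Delta}$, all of them have color $1$ in $X'$, and then $v$ is not frozen in $X'$.

Take a ray with colors $3,1,3,1,\dots$ in $X$, and consider every fourth vertex, starting with the first. No two of these vertices are adjacent to the same component of $F_{12}$, so the events above are independent. Hence $X'$ almost surely has a vertex that is not frozen. By Lemma 4.1, it has no frozen vertex at all. ∎

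*Proof of Theorem 1.2.* A coloring without frozen vertices is mendable. To give $v$ a new color $b$, first recolor each neighbor of color $b$ within its own branch. So Lemma 4.3 gives condition (6), and Theorem 3.3 gives (1). Corollary 3.9 gives (3). It also gives (2), after we attach branches to make the Borel forest $\Delta$-regular. ∎

## 5 $\mathsf{BOREL}\not\subseteq\mathsf{RLOCAL}(o(\log n))$

Consider the following LCL problem $\Pi$.

> Orient all edges, and choose an edge set $\Lambda$ in which every vertex has degree $0$ or $2$. Every vertex not incident to $\Lambda$ must have even out-degree.

On $T$, the set $\Lambda$ is a union of disjoint doubly infinite paths. Allowing such paths as exceptions is an idea from [BCG+22a].

**Lemma 5.1.** *No restriction $\Pi|\mathcal V'$ has a mendable solution.*

*Proof.* A finite forest with all degrees even has no edges. So two solutions that differ at finitely many vertices have the same set $\Lambda$. Since $\Delta\ge3$, a configuration with two $\Lambda$-edges can be placed at a vertex in ways that use different edges. Hence, if there is a mendable solution, $\mathcal V'$ contains no such configuration.

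Now all out-degrees are even. By the same parity argument, two solutions that differ at finitely many vertices are equal. So there is only one state at each vertex. This state is invariant under permuting the half-edges, so all edges point in or all point out. No solution uses only this state. ∎

**Lemma 5.2.** *$\Pi\in\mathsf{BOREL}$.*

*Proof.* Fix a Borel linear order on the vertices, and use it for all choices below. Let each vertex pair up two of its edges. This partitions the edges into paths, with each vertex interior to exactly one path. Put the doubly infinite paths into $\Lambda$. Every other path has an endpoint, so we can give it a direction in a Borel way.

For $v$ not incident to $\Lambda$, let $\varphi(v)$ be its successor on the path to which it is interior. Put $e_v=\{v,\varphi(v)\}$. These edges are distinct. Orient all other edges arbitrarily. Call the elements of $\varphi^{-1}(v)$ the children of $v$.

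If $v\in\operatorname{dom}\varphi$ has finitely many descendants, orient $e_v$ so that $v$ has even out-degree, working upward from the leaves. Let $W$ be the set of the remaining vertices of $\operatorname{dom}\varphi$. Each $v\in W$ has a child in $W$; choose one and call it $\psi(v)$. The map $\psi$ is injective and has no periodic points. So it partitions $W$ into doubly infinite paths and rays $v_0,v_1=\psi(v_0),v_2=\psi(v_1),\dots$.

Add these doubly infinite paths to $\Lambda$ and orient their edges arbitrarily. Orient $e_{v_0}$ arbitrarily for every ray. Finally, along each ray, successively orient $e_{v_{k+1}}$ so that $v_k$ has even out-degree. At that moment all other edges at $v_k$ are already oriented, because each of its other children starts a ray or has finitely many descendants. All steps are Borel. ∎

Theorem 1.3 follows from Lemmas 5.1 and 5.2 and Theorem 3.3.

## References

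- [AM03] D. Achlioptas, C. Moore. Almost all graphs with average degree 4 are 3-colorable. *J. Comput. System Sci.*, 2003.
- [BCG+22a] S. Brandt, Y.-J. Chang, J. Grebík, C. Grunau, V. Rozhoň, Z. Vidnyánszky. Local problems on trees from the perspectives of distributed algorithms, finitary factors, and descriptive combinatorics. ITCS 2022; arXiv:2106.02066.
- [BCG+22b] S. Brandt, Y.-J. Chang, J. Grebík, C. Grunau, V. Rozhoň, Z. Vidnyánszky. Deterministic distributed algorithms and measurable combinatorics on Δ-regular forests. arXiv:2204.09329.
- [Ber23] A. Bernshteyn. Distributed algorithms, the Lovász Local Lemma, and descriptive combinatorics. *Invent. Math.*, 2023.
- [BHM+22] A. Balliu, J. Hirvonen, D. Melnyk, D. Olivetti, J. Rybicki, J. Suomela. Local mending. SIROCCO 2022.
- [CHL+20] Y.-J. Chang, Q. He, W. Li, S. Pettie, J. Uitto. Distributed edge coloring and a special case of the constructive Lovász Local Lemma. *ACM Trans. Algorithms*, 2020.
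- [CHV20] E. Csóka, V. Harangi, B. Virág. Entropy and expansion. *Ann. Inst. H. Poincaré Probab. Statist.*, 2020.
- [CP19] Y.-J. Chang, S. Pettie. A time hierarchy theorem for the LOCAL model. *SIAM J. Comput.*, 2019.
- [Grü70] B. Grünbaum. A problem in graph coloring. *Amer. Math. Monthly*, 1970.
- [HSW17] A. Holroyd, O. Schramm, D. Wilson. Finitary coloring. *Ann. Probab.*, 2017.
- [KM20] A. Kechris, A. Marks. Descriptive graph combinatorics. Preprint, 2020.
- [Kos78] A. Kostochka. Degree, girth and chromatic number. In *Combinatorics (Keszthely, 1976)*, 1978.
- [Kun21] G. Kun. The measurable Hall theorem fails for treeings. Preprint, 2021.
- [Lin92] N. Linial. Locality in distributed graph algorithms. *SIAM J. Comput.*, 1992.
- [LN11] R. Lyons, F. Nazarov. Perfect matchings as IID factors on non-amenable groups. *European J. Combin.*, 2011.
- [Mar16] A. Marks. A determinacy approach to Borel combinatorics. *J. Amer. Math. Soc.*, 2016.
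- [MR89] G. Miller, J. Reif. Parallel tree contraction, part 1: Fundamentals. *Adv. Comput. Res.*, 1989.
- [Rah16] M. Rahman. Factor of IID percolation on trees. *SIAM J. Discrete Math.*, 2016.
- [SW07] L. Shi, N. Wormald. Colouring random 4-regular graphs. *Combin. Probab. Comput.*, 2007.
- [Tho24] R. Thornton. Factor of iid colorings of trees. Preprint, 2024.
- [ZK07] L. Zdeborová, F. Krząkała. Phase transitions in the coloring of random graphs. *Phys. Rev. E*, 2007.
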